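\documentclass[leqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{intproposition}{Proposition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\grade}{grade}
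\DeclareMathOperator{\height}{height}

\begin{document}

\title[Negative Intersection Multiplicities on a Hypersurface]{Negative
Intersection Multiplicities for Two Modules of Finite Projective Dimension over
a Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two modules, both of finite projective dimension and of dimension
two, over a four-dimensional isolated hypersurface singularity, whose supports
meet only at the closed point and whose intersection multiplicity is negative.
Thus Serre positivity fails over complete intersections for pairs of modules of
finite projective dimension, although vanishing is a theorem there. The modules
are obtained from twisted resolutions built with Koszul complexes, and the
multiplicity is read off from the zero loci of sections. The same construction
gives a quasi-complete intersection ideal whose grade is smaller than its height.
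\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a regular local ring, and let $M$ and $N$ be finitely generated
modules whose tensor product is nonzero and of finite length. Serre
\cite{Serre} defined their intersection multiplicity by
\[
\chi(M,N)=\sum_i(-1)^i\,\ell\bigl(\Tor_i^R(M,N)\bigr),
\]
and singled out three properties:
\begin{enumerate}
\item $\dim M+\dim N\leqslant\dim R$;
\item $\chi(M,N)=0$ if $\dim M+\dim N<\dim R$;
\item $\chi(M,N)>0$ if $\dim M+\dim N=\dim R$.
\end{enumerate}
He proved the first in general, and the other two for unramified rings. The
second is due in general to Roberts \cite{Roberts85} and to Gillet and Soul\'e
\cite{GS}. A proof of the third in the ramified case has recently been announced
\cite{OpenAI}.

The sum makes sense over any local ring as soon as one of the modules has finite
projective dimension, and Peskine and Szpiro \cite{PS74} established all three
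properties in the graded case. Without a grading this hypothesis is too weak.
Dutta, Hochster and McLaughlin \cite{DHM} disproved (2), and Ma \cite{Ma} has
recently disproved (1); see also \cite{KC}.

However, much survives when \emph{both} modules have finite projective dimension
and $R$ is a complete intersection. The vanishing theorem of
\cite{Roberts85,GS} holds in this setting. Over a hypersurface containing a
field, (1) holds as well, by a theorem of Hochster \cite{Hochster}. This leaves
positivity; we refer to \cite{Roberts12} for the history of the problem. Foxby
\cite{Foxby} proved it when one of the modules has dimension at most one. In the
other direction, Roberts \cite{Roberts91} showed that perfect complexes which
define effective cycles on a singular variety can have negative multiplicity.
Our first result is that positivity, and even non-negativity, is false for
modules over a hypersurface, in the first case not covered by Foxby's theorem.

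Our construction resembles that of Gillet and \"Unl\"u \cite{GU}. For a
submanifold which has no holomorphic Koszul resolution, they construct a twisted
complex, in the sense of Brown \cite{Brown} and Toledo and Tong \cite{TT78}, by
correcting a Koszul differential one term at a time. They then read off the
fundamental class through the Gauss--Bonnet formula. We work over a
local ring. Our subvariety is not the zero locus of a section, but a multiple of
its cycle is a \emph{difference} of zero loci. Twisted complexes turn this
difference into the resolution of a module. The multiplicity is then a
difference of local Gauss--Bonnet numbers, and we arrange for the negative terms
to be the larger ones. The superconnections of \cite{GU} will not be needed.

We now state the results precisely.

\begin{maintheorem}[{\bf A}]
Let $k$ be an algebraically closed field, let $n\geqslant4$ be an integer which
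is invertible in $k$, and let
\[
R=k[[x_1,x_2,x_3,y_1,y_2]]\big/
\bigl(x_1x_2x_3+(x_1+x_2+x_3)^n+y_1y_2(y_1+y_2)\bigr).
\]
Then $R$ is an isolated singularity of dimension four, and there are finitely
generated $R$-modules $M$ and $N$ such that:
\begin{itemize}
\item both $M$ and $N$ have finite projective dimension;
\item $\dim M=\dim N=2$, and $M\otimes_RN$ has finite length;
\item $\chi(M,N)=3n(6-n)$.
\end{itemize}
In particular the multiplicity is zero for $n=6$, and negative for
$n\geqslant7$.
\end{maintheorem}

Theorem A is proved in Sections~\ref{s:planes} and~\ref{s:mult} (see
Lemma~\ref{isolated} and Theorem~\ref{thmA}). Corollary~\ref{alldims} extends
it to every pair of dimensions which Foxby's theorem leaves open.

The modules are supplied by the following statement, which is proved in
Section~\ref{s:res}. Write $\cT$ for the triangulated category of bounded
complexes of finitely generated modules which have finite projective dimension
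at every non-maximal prime.

\begin{intproposition}
Let $R$ be a Gorenstein local ring of positive dimension, and let $L$ be a module
in $\cT$ whose class in $K_0(\cT)$ is zero. Then there is an exact sequence
$0\to T\to M\to L\to0$ in which $T$ has finite length and $M$ has finite
projective dimension.
\end{intproposition}

The ideas in its proof have known sources. The extension of perfect complexes
across the closed point is due to Thomason and Trobaugh \cite{TT90}, and Roberts
and Srinivas \cite{RS} used it to produce modules of finite length and finite
projective dimension. What is new in Theorem A is the configuration of planes to
which the proposition is applied.

The last two sections treat a second problem. An ideal $I$ of a local ring $A$
is a \emph{quasi-complete intersection} if the Koszul homology $H_*$ of a set of
generators has $H_1$ free over $A/I$ and $H_*=\bigwedge^*H_1$. These ideals were
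introduced by Blanco, Majadas and Rodicio \cite{BMR}. Avramov, Henriques and
\c{S}ega \cite{AHS} showed that they share many properties of ideals generated
by regular sequences. They left open whether the grade of $I$ always equals its
height, and whether the Cohen--Macaulay property descends from $A/I$ to $A$.

\begin{maintheorem}[{\bf B}]
Over every field there is a complete local algebra $A$ of dimension one, with a
quasi-complete intersection ideal $I$ generated by two elements, such that
\[
\grade I=0,\qquad\height I=1.
\]
In particular $A/I$ is Cohen--Macaulay and $A$ is not.
\end{maintheorem}

Theorem B is proved in Proposition~\ref{cyclic} and Theorem~\ref{thmB}. We know
of no earlier example with the properties in either theorem. We do not decide
whether (1) holds for two modules of finite projective dimension over a complete
intersection of higher codimension.

\section{Intersection Multiplicities}

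In this section we fix notation and record two standard facts. Throughout,
$(R,\m,k)$ is a commutative noetherian local ring. Modules are finitely
generated, apart from injective hulls and the terms of $\Hom$ complexes.
Complexes are graded homologically, and $G[i]$ denotes $G$ moved up by $i$
places. A \emph{finite free complex} is a bounded complex of finitely generated
free modules. A general reference is \cite{BH}.

For a closed subset $W$ of $\Spec R$, let $G(W)$ be the Grothendieck group of
modules supported on $W$. If $N$ has finite projective dimension and
$W\cap\Supp N=\{\m\}$, the long exact sequence of $\Tor$ shows that
$\chi(-,N)$ is a homomorphism $G(W)\to\mathbb Z$.

The first fact is the local form of the Gauss--Bonnet formula: the Euler
characteristic of the Koszul complex of a section counts its zeros.

\begin{lemma}\label{GB}
Let $a,b$ be a regular sequence in $R$, and let $B$ be a Cohen--Macaulay module
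of dimension two such that $B/(a,b)B$ has finite length. Then
\[
\chi\bigl(R/(a,b),B\bigr)=\ell\bigl(B/(a,b)B\bigr).
\]
\end{lemma}

\begin{proof}
The Koszul complex on $a,b$ resolves $R/(a,b)$. It stays acyclic after tensoring
with $B$, because $a,b$ is a system of parameters for $B$.
\end{proof}

By a \emph{plane} we mean a closed set $V(\p)$ for which $R/\p$ is regular of
dimension two.

\begin{lemma}\label{planes}
Let $W$ be the union of distinct planes $V(\p_1),\dots,V(\p_r)$. For every module
$L$ supported on $W$,
\[
[L]=\sum_i\ell(L_{\p_i})\,[R/\p_i]\qquad\text{in }G(W).
\]
\end{lemma}

\begin{proof}
Take a prime filtration of $L$. The quotient $R/\p_i$ occurs $\ell(L_{\p_i})$
times. Any other quotient is a torsion module over one of the regular rings
$R/\p_i$. It has a finite free resolution over that ring, in which the
alternating sum of the ranks is zero, so its class vanishes.
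\end{proof}

\section{Twisted Complexes}

From here to the end of Section~\ref{s:res}, the ring $R$ is Gorenstein of
dimension $d\geqslant1$.

\begin{definition}
A twisted complex with columns $G^0,\dots,G^s$ is the graded module
$\bigoplus_pG^p$ with a differential $\delta=\sum_{j\geqslant0}\delta_j$, where
$\delta_j$ maps $G^p$ to $G^{p+j}$ and $\delta_0$ is the given differential of
the columns. It is a twisted resolution of $M$ if its only homology is $M$, in
degree zero.
\end{definition}

A mapping cone is a twisted complex with two columns. Taking the cone of a chain
map into or out of a twisted complex adds one column.

For a system of parameters $\ba=a_1,\dots,a_d$, let $K(\ba)$ be the Koszul
complex. It is a resolution of $R/(\ba)$. Let $I(\ba)$ be its part of positive
degree, moved down one place, and let $\epsilon:I(\ba)\to R$ be induced by the
Koszul differential. Thus $K(\ba)=\Cone(\epsilon)$.

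The next lemma constructs, one step at a time, the components of a twisting
differential on a Koszul column. In \cite{GU} the obstruction at each step
vanishes by projectivity. Here it is removed by raising a parameter to a power.

\begin{lemma}\label{extend}
Let $G$ be a complex such that $H_j(G)$ has finite length for $0\leqslant j<d$,
and let $c\in G_0$ be a cycle. There are a system of parameters $\ba$ and a chain
map $K(\ba)\to G$ which sends $1$ to $c$.
\end{lemma}

\begin{proof}
Fix a system of parameters $b_1,\dots,b_d$. Suppose that $0\leqslant l<d$, that
we have chosen powers $a_1,\dots,a_l$ of $b_1,\dots,b_l$, and that
$\psi:K=K(a_1,\dots,a_l)\to G$ is a chain map with $\psi(1)=c$. The complex
$\Hom(K,G)$ has a finite filtration whose quotients are finite sums of the
complexes $G[-j]$ with $0\leqslant j\leqslant l$. Hence $H_0\Hom(K,G)$ has finite
length, and $a_{l+1}\psi$ is null-homotopic for some power $a_{l+1}$ of
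$b_{l+1}$. A null-homotopy extends $\psi$ to the cone of $a_{l+1}:K\to K$, which
is $K(a_1,\dots,a_{l+1})$.
\end{proof}

\begin{corollary}\label{null}
Let $\varphi:F\to G$ be a chain map, and suppose that $H_j\Hom(F,G)$ has finite
length for $0\leqslant j<d$. Then for some system of parameters $\ba$ the
composite
\[
I(\ba)\otimes F\xrightarrow{\ \epsilon\otimes1\ }F\xrightarrow{\ \varphi\ }G
\]
is null-homotopic.
\end{corollary}

\begin{proof}
Apply the lemma to the cycle $\varphi$ of $\Hom(F,G)$. By adjunction, $\varphi$
extends to $K(\ba)\otimes F=\Cone(\epsilon\otimes1)$.
\end{proof}

\section{Complexes Perfect on the Punctured Spectrum}

The aim of this section is Proposition~\ref{dense}. It is a form of
\cite[Proposition 5.2.2]{TT90}, and the argument follows \cite{TT90,Thomason}.
We include the proof, since it needs nothing beyond Corollary~\ref{null}.

We work in the bounded derived category of $R$, with the subcategory $\cT$
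defined in the Introduction. A morphism is a \emph{punctured equivalence} if it
becomes an isomorphism at every prime $\p\neq\m$. This means that its cone has
homology of finite length. For example, $\epsilon\otimes1$ is a punctured
equivalence. Let $\cP\subset\cT$ consist of the complexes which receive a
punctured equivalence from a finite free complex.

\begin{lemma}\label{cones}
The class $\cP$ is closed under shifts, finite sums and cones.
\end{lemma}

\begin{proof}
Only cones need an argument. Let $L_1\to L_2$ be a morphism, let $P_i\to L_i$ be
punctured equivalences from finite free complexes, and let $C$ be the cone of
$P_2\to L_2$. The homology of $\Hom(P_1,C)$ has finite length. By
Corollary~\ref{null} we may replace $P_1$ by $I(\ba)\otimes P_1$ and assume that
$P_1\to L_2\to C$ is zero. Then $P_1\to L_2$ factors through $P_2$. We obtain a
morphism $\Cone(P_1\to P_2)\to\Cone(L_1\to L_2)$, which is a punctured
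equivalence by the five lemma.
\end{proof}

\begin{lemma}\label{double}
If $L$ is in $\cT$, then $L\oplus L[1]$ is in $\cP$.
\end{lemma}

\begin{proof}
Represent $L$ by a bounded below complex $F$ of finitely generated free modules.
Choose $s$ with $H_j(F)=0$ for $j>s$, and put $t=s+2d$. Let $\iota:P\to F$ be the
inclusion of the terms of degree at most $t$. Then $F/P\simeq\Omega[t+1]$ for a
module $\Omega$, so
\[
H_j\Hom(F,F/P)=\Ext_R^{t+1-j}(L,\Omega).
\]
By the Auslander--Buchsbaum formula, $L_\p$ has projective dimension at most
$s+d$ for $\p\neq\m$. Hence these modules have finite length for $j<d$.
Corollary~\ref{null}, applied to $F\to F/P$, gives a morphism
$\sigma:I(\ba)\otimes F\to P$ with $\iota\sigma=\epsilon\otimes1$ in the derived
category. Put
\[
\theta=\epsilon\otimes1-\sigma\circ(1\otimes\iota):\ I(\ba)\otimes P\longrightarrow P.
\]
Then $\iota\theta=0$. The maps $\iota\circ(\epsilon\otimes1)$ and $\iota$
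therefore extend to a morphism of triangles, with third component
\[
\Cone(\theta)\longrightarrow\Cone(0:L\to L)=L\oplus L[1].
\]

We check that this is a punctured equivalence. Localize at $\p\neq\m$, and use
$\epsilon$ to identify the homology of $I(\ba)\otimes P$ with that of $P$. In
degrees less than $t$, the map $\iota$ is bijective on homology, and so $\theta$
is zero on homology. In degree $t$, the map $\theta$ induces the identity,
because $H_t(F)=0$. In higher degrees $P$ vanishes. The long exact sequences of
the two cones now give the assertion.
\end{proof}

\begin{proposition}\label{dense}
If $L$ is in $\cT$ and $[L]=0$ in $K_0(\cT)$, then $L$ is in $\cP$.
\end{proposition}

\begin{proof}
For objects of $\cT$, write $L\sim L'$ if $L\oplus Q\cong L'\oplus Q'$ for some
$Q,Q'$ in $\cP$. By Lemma~\ref{double}, the equivalence classes form an abelian
group under direct sum, in which $L[1]$ is inverse to $L$. Given a triangle
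$L'\to L\to L''$, adding two trivial triangles gives a triangle
\[
L'\oplus L'[1]\longrightarrow L\oplus L'[1]\oplus L''[1]
\longrightarrow L''\oplus L''[1].
\]
Its middle term is in $\cP$ by the two lemmas, so $L\sim L'\oplus L''$. Thus the
equivalence class of an object depends only on its class in $K_0(\cT)$. If
$[L]=0$, then $L\oplus Q\cong Q'$ with $Q,Q'$ in $\cP$, and $L$ is the cone of a
morphism $Q\to Q'$.
\end{proof}

\section{Koszul Twisted Resolutions}\label{s:res}

We now pass from complexes to modules, and prove the Proposition of the
Introduction. Koszul columns are added on one side to remove the homology in
negative degrees, and on the other side to remove it in positive degrees.

\begin{proposition}\label{realize}
Let $L$ be a module in $\cT$ with $[L]=0$ in $K_0(\cT)$. There is an exact
sequence
\[
0\longrightarrow T\longrightarrow M\longrightarrow L\longrightarrow0
\]
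in which $T$ has finite length and $M$ has finite projective dimension.
\end{proposition}

\begin{proof}
By Proposition~\ref{dense}, there is a chain map $\varphi:P\to L$ from a finite
free complex which is a punctured equivalence. We shall enlarge $P$ to a twisted
resolution of $M$.

\textit{Step 1}: Let $C=\Cone(\varphi)$, and suppose that its lowest nonzero
homology lies in a degree $i\leqslant0$. Apply Lemma~\ref{extend} to cycles which
generate $H_i(C)$. We get a finite sum $K$ of Koszul complexes on systems of
parameters, and a chain map $K[i]\to C$ which is surjective on $H_i$. Its two
components are a chain map $K[i-1]\to P$ and a null-homotopy of the composite of
that map with $\varphi$. So $\varphi$ extends to a chain map $\varphi'$ on the
twisted complex
\[
P'=\Cone(K[i-1]\to P),
\]
and $\Cone(\varphi')\cong\Cone(K[i]\to C)$. This cone has homology of finite
length, and none in degrees $\leqslant i$.

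After finitely many repetitions we may assume that $H_j(C)=0$ for $j\leqslant0$.
Then:
\begin{itemize}
\item $H_j(P)=0$ for $j<0$;
\item $H_0(P)\to L$ is surjective, with kernel of finite length;
\item $H_j(P)$ has finite length for $j>0$.
\end{itemize}

\textit{Step 2}: Suppose that the highest nonzero homology of $P$ lies in a
degree $t\geqslant1$. Let $E$ be the injective hull of $k$. Embed $H_t(P)$ in
some $E^r$, and extend the embedding to $P_t/\partial P_{t+1}$. The image is
finitely generated, so it is killed by a system of parameters $\ba$. Since
$R/(\ba)$ is artinian and Gorenstein, $\Hom(R/(\ba),E)\cong R/(\ba)$. We have
thus found a chain map $P\to(R/(\ba))^r[t]$ which is injective on $H_t$. Lift it
to $K(\ba)^r[t]$, and put
\[
P'=\Cone\bigl(P\to K(\ba)^r[t]\bigr)[-1].
\]
Then $H_j(P')=0$ for $j\geqslant t$. The projection $P'\to P$ is surjective on
$H_{t-1}$, with kernel of finite length, and is bijective on homology in lower
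degrees. Hence $P'\to P\to L$ retains the three properties above.

After finitely many repetitions, $P$ is a finite free complex whose only homology
is $M=H_0(P)$. This module has the required properties.
\end{proof}

\section{Two Triples of Planes}\label{s:planes}

In this section and the next, $k$, $n$ and $R$ are as in Theorem A. Put
\[
y_3=-y_1-y_2,\qquad u=x_1+x_2+x_3,\qquad q=x_1y_2-x_2y_1 .
\]
The equation of $R$ is then $f=g(x)-y_1y_2y_3$, where $g(x)=x_1x_2x_3+u^n$.

\begin{lemma}\label{isolated}
The ring $R$ is regular at every non-maximal prime. In particular every
$R$-module is in $\cT$.
\end{lemma}

\begin{proof}
Work modulo a prime which contains $f$ and its five partial derivatives. There
$x_2x_3=x_1x_3=x_1x_2=-nu^{n-1}$. If $u\neq0$, the $x_i$ are nonzero and equal,
and so $1=-n3^{n-1}x_1^{n-3}$. This is impossible, since $x_1$ is not a unit.
Hence $u=0$, two of the $x_i$ vanish, and so does the third. Now $y_1y_2y_3$
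vanishes together with its derivatives. The three linear forms $y_i$ are pairwise
independent, so $y_1=y_2=0$. Thus the prime is maximal, and the Jacobian
criterion applies at all other primes.
\end{proof}

Let $\zeta_1,\zeta_2,\zeta_3$ be the cube roots of unity in $k$, listed with
multiplicity in characteristic three. Put $B=k[[y_1,y_2]]$, and define
surjections
\[
\pi_j:R\to B,\qquad \pi_j(x_i)=\zeta_jy_i,\quad\pi_j(y_i)=y_i .
\]
They are well defined, since $u\mapsto0$ and $x_1x_2x_3\mapsto y_1y_2y_3$. Let
$B_j$ be $B$, regarded as an $R$-module through $\pi_j$. The supports of the
$B_j$ are our first triple of planes. Put
\[
L=(B_1\oplus B_2\oplus B_3)^{\oplus n},\qquad W=V(u,q).
\]

\begin{lemma}\label{difference}
The pairs $u,q$ and $x_i,y_i$ are regular sequences in $R$. The modules $L$ and
$R/(x_i,y_i)$ are supported on $W$, which is a union of planes, and in $G(W)$
\begin{equation}\label{eq:diff}
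[L]=n\,[R/(u,q)]-\sum_{i=1}^3\,[R/(x_i,y_i)].
\end{equation}
\end{lemma}

\begin{proof}
The ring $R/(u,q)$ is the completion of the graded ring
\[
k[x_1,x_2,y_1,y_2]/(q,\ x_1x_2x_3-y_1y_2y_3),\qquad x_3=-x_1-x_2 .
\]
Identify the quadric $q=0$ in $\mathbb P^3$ with $\mathbb P^1\times\mathbb P^1$
by putting $x_i=\lambda v_i$ and $y_i=\mu v_i$, where $v_1+v_2+v_3=0$. The cubic
becomes
\[
(\lambda^3-\mu^3)\,v_1v_2v_3 .
\]
Its divisor is a sum of six lines. The cone over the line $\lambda=\zeta_j\mu$ is
the support of $B_j$. The cone over the line $v_i=0$ is the plane with ring
$\Lambda_i=R/(u,x_i,y_i)$. On the other hand, $f\equiv u^n$ modulo $(x_i,y_i)$,
so $R/(x_i,y_i)$ is supported on that same plane, with generic length $n$.
Lemma~\ref{planes} gives
\[
[R/(u,q)]=\sum_j[B_j]+\sum_i[\Lambda_i],\qquad
[R/(x_i,y_i)]=n\,[\Lambda_i],
\]
and \eqref{eq:diff} follows. Each of the four pairs defines a quotient of
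dimension two of the four-dimensional Cohen--Macaulay ring $R$, so it is a
regular sequence.
\end{proof}

The second triple of planes is the image of the first under an automorphism. Fix
a primitive $n$-th root of unity $\rho$, and put
$(\alpha_1,\alpha_2,\alpha_3)=(1,\rho,\rho^{-1})$. These are distinct $n$-th
roots of unity with product one.

\begin{lemma}\label{auto}
There are $\xi_1,\xi_2,\xi_3\in k[[x_1,x_2,x_3]]$ such that
$\xi_i\equiv\alpha_ix_i$ modulo $(x)^2$ and $g(\xi)=g(x)$.
\end{lemma}

\begin{proof}
Start with $\xi_i=\alpha_ix_i$. Then $g(\xi)-g(x)=(\sum\alpha_ix_i)^n-u^n$ is a
form of degree $n$ in which no pure power $x_i^n$ occurs. Suppose inductively
that $g(\xi)-g(x)$ is congruent modulo $(x)^{e+1}$ to a form $\Phi$ of degree
$e\geqslant n$. We remove $\Phi$ by two kinds of substitution.

First suppose that $\Phi$ contains a pure power $x_i^e$, so that $e>n$. Choose
$j\neq i$, put $a=cx_i^{e-n}$ with $c\in k$, and replace $\xi_i,\xi_j$ by
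$(1+a)\xi_i$ and $(1+a)^{-1}\xi_j$. The product $\xi_1\xi_2\xi_3$ is unchanged.
Modulo $(x)^{e+1}$, the series $(\xi_1+\xi_2+\xi_3)^n$ changes by
\[
nc\,x_i^{e-n}(\alpha_ix_i-\alpha_jx_j)
(\alpha_1x_1+\alpha_2x_2+\alpha_3x_3)^{n-1}.
\]
The only pure power in this form is $nc\,x_i^e$. As $n$ is invertible, we can
remove the pure powers from $\Phi$ one at a time.

Now $\Phi=p_1x_2x_3+p_2x_1x_3+p_3x_1x_2$, with forms $p_i$ of degree $e-2$.
Replace each $\xi_i$ by $\xi_i-\alpha_ip_i$. Since $e\geqslant n\geqslant4$, the
product $\xi_1\xi_2\xi_3$ changes by $-\Phi$ modulo $(x)^{e+1}$. The change in
$(\xi_1+\xi_2+\xi_3)^n$ has order at least $(n-1)+(e-2)\geqslant e+1$. Thus
$g(\xi)\equiv g(x)$ modulo $(x)^{e+1}$.

The corrections made at stage $e$ have order at least $\max(2,e-n+1)$. So they
preserve the linear terms, and the process converges.
\end{proof}

The substitution $x_i\mapsto\xi_i$, $y_i\mapsto y_i$ has invertible linear part
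and fixes $f$. It therefore defines an automorphism $\gamma$ of $R$. Let $B_j'$
be $B$, regarded as an $R$-module through $\pi_j\circ\gamma$.

\begin{lemma}\label{lengths}
For all $i$ and $j$,
\[
\ell\bigl(B'_j/(u,q)B'_j\bigr)=2,\qquad
\ell\bigl(B'_j/(x_i,y_i)B'_j\bigr)=n-2 .
\]
\end{lemma}

\begin{proof}
The map $\pi_j\gamma$ sends $x_i$ to $\zeta_j\alpha_iy_i$ plus terms of higher
order. The initial forms of the images of $u$ and $q$ are therefore
\[
\zeta_j(\alpha_1y_1+\alpha_2y_2+\alpha_3y_3)
\qquad\text{and}\qquad
\zeta_j(\alpha_1-\alpha_2)\,y_1y_2 .
\]
Write $\{1,2,3\}=\{i,i',i''\}$. On the line $y_i=0$ the first form restricts to
$\zeta_j(\alpha_{i'}-\alpha_{i''})y_{i'}$, which is not zero. So the two forms
are coprime, of degrees one and two, and the first length is $2$.

The second length is the order of the image of $x_i$ in the discrete valuation
ring $B/(y_i)$. In that ring the images of $u$, $x_{i'}$ and $x_{i''}$ have order
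one, and the equation $f=0$ reads $x_ix_{i'}x_{i''}=-u^n$. Hence the image of
$x_i$ has order $n-2$.
\end{proof}

\section{Computation of the Multiplicity}\label{s:mult}

Each module on the right of \eqref{eq:diff} is resolved by a Koszul complex with
ranks $1,2,1$, so its class in $K_0(\cT)$ is zero. The same is then true of $L$.
Proposition~\ref{realize} gives a module $M$ of finite projective dimension which
maps onto $L$ with kernel of finite length. Let $N$ be obtained from $M$ by
restriction of scalars along $\gamma$.

\begin{theorem}\label{thmA}
The modules $M$ and $N$ have finite projective dimension and dimension two, their
tensor product has finite length, and $\chi(M,N)=3n(6-n)$.
\end{theorem}

\begin{proof}
Since $\gamma$ is an automorphism, $N$ has finite projective dimension. It maps
onto $(B_1'\oplus B_2'\oplus B_3')^{\oplus n}$ with kernel of finite length. So
$Z=\Supp N$ is a union of planes, as is $\Supp M\subset W$. By
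Lemma~\ref{lengths} we have $Z\cap W=\{\m\}$, and hence $M\otimes N$ has finite
length.

Lemma~\ref{planes} gives $[N]=n\sum_j[B'_j]$ in $G(Z)$. By Lemmas~\ref{GB}
and~\ref{lengths},
\[
\chi\bigl(R/(u,q),N\bigr)=6n,\qquad
\chi\bigl(R/(x_i,y_i),N\bigr)=3n(n-2).
\]
Lemma~\ref{planes} also gives $[M]=[L]$ in $G(W)$. Because $N$ has finite
projective dimension, we may apply $\chi(-,N)$ to \eqref{eq:diff}, and we find
\[
\chi(M,N)=n\cdot6n-3\cdot3n(n-2)=3n(6-n).\qedhere
\]
\end{proof}

This proves Theorem A.

\begin{corollary}\label{alldims}
Let $r,s\geqslant2$. Over every algebraically closed field there is a local
hypersurface of dimension $r+s$, with modules $M'$ and $N'$ of finite projective
dimension and of dimensions $r$ and $s$, such that $M'\otimes N'$ has finite
length and $\chi(M',N')<0$.
\end{corollary}

\begin{proof}
Take $n=7$ or $n=8$, whichever is invertible in the field. Put
\[
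R'=R[[v_1,\dots,v_{r-2},w_1,\dots,w_{s-2}]],
\]
and let $M'=M\otimes_RR'/(w)$ and $N'=N\otimes_RR'/(v)$. If $F$ is a finite free
resolution of $M$, then its tensor product with the Koszul complex on $w$ over
$R'$ resolves $M'$, and likewise for $N'$. The sequence $w$ is regular on $N'$,
with quotient $N$. Hence $\Tor^{R'}(M',N')=\Tor^R(M,N)$.
\end{proof}

\section{Koszul Twisted Resolutions II}

For Theorem B we need a ring in place of a module. When the support is a curve,
this can be arranged with further Koszul columns.

\begin{proposition}\label{cyclic}
Let $R$ be Gorenstein of dimension $d\geqslant2$. Let $L$ be a cyclic module of
dimension one in $\cT$, with $[L]=0$ in $K_0(\cT)$. There is an ideal $J$ such
that $R/J$ has finite projective dimension and the same support as $L$.
\end{proposition}

\begin{proof}
By Proposition~\ref{realize} there is a module $M$ of finite projective
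dimension, with the same support as $L$, which has generators $e,t_1,\dots,t_r$
such that each $t_i$ is killed by a power of $\m$. It is enough to show that $r$
can be lowered if it is positive.

The ideal $\ann M$ has height $d-1$. Choose a system of parameters $\ba$ with
$a_2,\dots,a_d\in\ann M$, and replace $a_1$ by a power so that $a_1t_1=0$. The
relations among the $a_i$ are generated by the Koszul relations. Hence
\[
a_1\mapsto e,\qquad a_2\mapsto t_1,\qquad a_i\mapsto0\quad(i>2)
\]
defines a homomorphism from the ideal $(\ba)$ to $M$. Pushing out the inclusion
$(\ba)\subset R$ along it gives an exact sequence
\[
0\longrightarrow M\longrightarrow M'\longrightarrow R/(\ba)\longrightarrow0 .
\]
The module $M'$ has a twisted resolution whose columns are $K(\ba)$ and a
resolution of $M$. So it has finite projective dimension, and its support is that
of $M$. If $e'$ is the image of $1\in R$, then $e=a_1e'$ and $t_1=a_2e'$. Thus
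$M'$ is generated by $e',t_2,\dots,t_r$.
\end{proof}

\section{Quasi-Complete Intersections}

Let $k$ be any field, and put
\[
S=k[[c_{11},c_{12},c_{21},c_{22},g_1,g_2]],\qquad
f_i=c_{i1}g_1+c_{i2}g_2,\qquad R=S/(f_1,f_2).
\]
The elements $f_1,f_2$ are irreducible and not associate, so $R$ is a complete
intersection of dimension four. Write $\bg=g_1,g_2$. We shall use the quotients
\[
D=R/(\bg)=k[[c_{11},c_{12},c_{21},c_{22}]],\qquad
\Pi=R/(c_{11},c_{12},c_{21},c_{22})=k[[g_1,g_2]].
\]

\begin{lemma}\label{curve}
There is a quotient ring $A$ of $R$, of dimension one, such that $A/\bg A$ has
finite length and $\Tor_i^R(A,D)=0$ for $i>0$.
\end{lemma}

\begin{proof}
The Jacobian determinant of $f_1,f_2$ with respect to $c_{1j},c_{2j}$ is $g_j^2$.
So $R$ is regular at every prime which does not contain both $g_1$ and $g_2$.
This includes every non-maximal prime in the support of $\Pi$, and hence $\Pi$ is
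in $\cT$. The exact sequence
\[
0\longrightarrow\Pi\xrightarrow{\ g_1\ }\Pi\longrightarrow L\longrightarrow0
\]
shows that $L=k[[g_2]]$ is in $\cT$ and has class zero.
Proposition~\ref{cyclic} gives a quotient $A=R/J$ of finite projective dimension
with the same support as $L$. In particular $A\otimes_RD=A/\bg A$ has finite
length.

The minimal free resolution $F$ of $A$ has length at most four. So $F\otimes_RD$
is a complex of free $D$-modules, of length at most the depth of $D$, with
homology of finite length. By the acyclicity lemma \cite[Lemme 1.8]{PS73}, such a
complex has no homology in positive degrees.
\end{proof}

\begin{theorem}\label{thmB}
The ideal $I=\bg A$ is a quasi-complete intersection of grade zero and height
one.
\end{theorem}

\begin{proof}
Both $f_1,f_2$ and $g_1,g_2$ are regular sequences in $S$. So there are
quasi-isomorphisms of Koszul algebras
\[
K(\bg;R)\longleftarrow K(f_1,f_2,\bg;S)\longrightarrow K(f_1,f_2;D).
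\]
The last has zero differential, since the $f_i$ vanish in $D$. Thus the homology
algebra of $K(\bg;R)$ is $\bigwedge_D^*D^2$. Its components are free over $D$, so
by Lemma~\ref{curve} they have no higher $\Tor$ with $A$. The K\"unneth spectral
sequence then shows that the map of algebras
\[
H_*\bigl(K(\bg;R)\bigr)\otimes_RA\longrightarrow H_*\bigl(K(\bg;A)\bigr)
\]
is bijective. Hence the target is the exterior algebra on a free $A/I$-module of
rank two, and $I$ is a quasi-complete intersection.

In particular $\ann_AI=H_2(K(\bg;A))\cong A/I$ is not zero, so $I$ has grade
zero. Since $A$ has dimension one and $A/I$ has finite length, $I$ has height
one.
\end{proof}

This proves Theorem B.

\begin{remark}
Here $\dim A+\dim D=5>\dim R$. So $A$ and $D$ violate the dimension inequality
(1), whose failure in general is due to Ma \cite{Ma}, over a complete
intersection of codimension two. Only $A$ has finite projective dimension.
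\end{remark}

\end{document}
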